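# Arithmetic degrees of subvarieties are products of cohomological Lyapunov multipliers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Song, Xie and Yang proved that, for a surjective endomorphism in characteristic zero, the arithmetic degree of a point with dense orbit is a cohomological Lyapunov multiplier. We extend this to subvarieties of every dimension and to every characteristic. For a uniform version of the arithmetic degree, we extend it to all dominant rational maps. The uniform version is needed: we disprove the Kawaguchi–Silverman conjecture over $\mathbb F_p(t)$ by a dense orbit with no arithmetic degree. In characteristic zero, the same construction shows that the Kawaguchi–Silverman conjecture implies the dynamical Mordell–Lang conjecture.

## 1. Results

Let $K$ be an infinite finitely generated field. Let $X\subset\mathbb P^N_K$ be a normal, geometrically integral projective variety of dimension $d\ge1$, and let $f:X\dashrightarrow X$ be dominant. Its dynamical degrees $\lambda_i$ exist and are log-concave [D, T]. Its *cohomological Lyapunov multipliers* are $\mu_i=\lambda_i/\lambda_{i-1}$, so $\mu_1\ge\dots\ge\mu_d>0$.

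Let $V\subset X$ be an integral closed subscheme of dimension $k<d$, with generic point $\omega$. Its orbit is *well defined* if $f$ is defined at each $\omega_n=f^n(\omega)$ and each $V_n=\overline{\{\omega_n\}}$ has dimension $k$. The orbit is *dense* if $\bigcup V_n$ is Zariski dense. It is *generic* if each proper closed subset contains $V_n$ for only finitely many $n$.

Let $h_n>0$ be the height of the cycle $f^n_*V$ (see §2). For $k=0$ it is comparable to $\max(1,h(f^n(x)))$, where $h$ is an ample Weil or Moriwaki height. Put
$$\underline\alpha_f(V)=\liminf_n h_n^{1/n},\qquad \overline\alpha_f(V)=\limsup_n h_n^{1/n},\qquad \alpha_f^*(V)=\lim_{\ell\to\infty}\Big(\sup_n\frac{h_{n+\ell}}{h_n}\Big)^{1/\ell}.$$
The last limit exists by submultiplicativity, and $1\le\underline\alpha\le\overline\alpha\le\alpha^*$. When $\underline\alpha=\overline\alpha$, their common value is the *arithmetic degree* $\alpha_f(V)$.

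### Previous results

The Kawaguchi–Silverman conjecture (KSC) [KS1] predicts that $\alpha_f(x)$ exists and equals $\lambda_1$ for every point with well-defined dense orbit.

* **Points, morphisms.** Kawaguchi and Silverman [KS2] proved that $\alpha_f(x)$ exists. Song, Xie and Yang [SXY] proved that it is some $\mu_i\ge1$ for dense orbits in characteristic zero.
* **Points, rational maps.** Matsuzawa [Ma] obtained both conclusions for *generic* orbits over $\overline{\mathbb Q}$. For arbitrary orbits, Hu and Song [HS] proved the upper bound $h_n\ll n^{2d}\lambda_1^n$.
* **Positive characteristic.** Zhou [Z] proved $\overline\alpha_f(x)\le\lambda_1$ over finitely generated fields, proved existence for morphisms, and stated KSC in this setting.
* **Subvarieties.** Dang, Ghioca, Hu, Lesieutre and Satriano [DGHLS] conjectured that $\alpha_f(V)$ exists. Song [So] proved $\overline\alpha_f(V)\le\max(\lambda_k,\lambda_{k+1})$ and showed that equality can fail for dense orbits.

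### New results

Let $\mathcal M_k$ be the multiset $\{\mu_1,\dots,\mu_d\}$ if $k=0$, and $\{\mu_1,\dots,\mu_d,1\}$ if $k\ge1$. Let $\mathcal P_k$ be the finite set of products of its submultisets of size $k+1$.

**Theorem A.** *Suppose that $V$ has a well-defined dense orbit.*

1. *We have $\alpha_f^*(V)\in\mathcal P_k\cap[1,\infty)$.*
2. *If $f$ is a morphism, then $\alpha_f(V)$ exists and equals $\alpha_f^*(V)$.*
3. *There is a proper closed subset $Z_f\subset X$, independent of $V$, such that if $V_n\subset Z_f$ for only finitely many $n$, then $\alpha_f(V)$ exists and equals $\alpha^*_f(V)$.*

The theorem of [SXY] is the case of morphisms with $k=0$ in characteristic zero. For $k=0$, part (3) replaces Matsuzawa's genericity hypothesis by a condition on a single closed set. For $k\ge1$, we obtain the existence conjectured in [DGHLS] for dense orbits of morphisms and generic orbits of rational maps, together with a finite list of possible values.

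A proper closed subset contains only finitely many hypersurfaces, and $\lambda_1>\lambda_2$ means $\mu_2<1$. This gives:

**Corollary.** *Let $f$ be any dominant rational self-map.*

* *For every hypersurface $V$ with well-defined infinite orbit, $\alpha_f(V)$ exists and equals $\lambda_d$ or some $\lambda_d/\mu_i$.*
* *If $\lambda_1>\lambda_2$, then $\alpha_f^*(x)=\lambda_1$ for every point with well-defined dense orbit.*

In Theorem A(1), one cannot replace $\alpha^*$ by $\alpha$ or $\overline\alpha$.

**Theorem B.** *Over $\mathbb F_p(t)$, let*
$$f(u,v,w)=\big(tu,\ (1-t)v,\ (u+v-1)w^2+t\big),\qquad x=(1,1,t).$$
*The orbit of $x$ is well defined and dense in $\mathbb P^3$. The multipliers of $f$ are $2,1,1$, and*
$$\underline\alpha_f(x)=1,\qquad \overline\alpha_f(x)=2^{1-1/p},\qquad \alpha_f^*(x)=2.$$
*In particular, KSC in positive characteristic [Z, Conjecture 3.15] is false.*

**Theorem C.** *Suppose $\operatorname{char}K=0$. Let $g:Y\dashrightarrow Y$ be a dominant self-map of a normal projective variety. Suppose that a well-defined dense orbit of a point meets a proper closed subset $Z$ at infinitely many times $n_1<n_2<\cdots$.*

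*Then there is a constant $C$ such that, for every large integer $D$, there are a dominant self-map $f$ of $Y\times\mathbb P^1$ over $\overline K$ and a point $x$ with well-defined dense orbit satisfying*
$$\underline\alpha_f(x)\le C<D\le\lambda_1(f),\qquad \overline\alpha_f(x)\ge(D/2)^{1-\liminf n_j/n_{j+1}}.$$
*Consequently, KSC for rational self-maps of normal projective varieties over $\overline K$ implies the dynamical Mordell–Lang conjecture over $\overline K$.*

We do not prove KSC in characteristic zero, nor the existence of $\alpha_f(x)$ there for all rational maps. By Theorem C, existence alone would force $n_{j+1}/n_j\to1$ for every such return set.

**Examples.** Let $f=(z_1^{a_1},\dots,z_d^{a_d})$ on $(\mathbb P^1_{\mathbb Q})^d$, with $a_1>\dots>a_d\ge2$, so that $\mu_i=a_i$. For $J\subset\{2,\dots,d\}$, the subvariety $V=\{z_i=2\text{ for }i\notin J\}$ has dense orbit and $\alpha_f(V)=\mu_1\prod_{j\in J}\mu_j$. So non-maximal products occur.

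The extra $1$ in $\mathcal M_k$ is also needed (compare [So, §5]). Let $E$ be an elliptic curve with complex multiplication by $\mathbb Z[i]$, let $f=[3+4i]\times[5]$, and let $V\subset E^2$ be the diagonal. The $V_n$ are distinct and have Néron–Tate height zero. Thus $\alpha_f(V)=25$, while $\mu_1=\mu_2=25$.

**Method.** We build on Xie's recursive inequalities [X1], which Matsuzawa [Ma] applied to points. We factor the height growth of $V$ into $k+1$ slopes and prove a recursive inequality for each. Restricting to generic linear sections bounds how often a multiplier can occur among the slopes. The use of the weak dynamical Mordell–Lang theorem in height estimates follows [X2].

## 2. Heights and slopes

### Standard facts

In characteristic $p$, a *model* is an integral projective $\mathbb F_p$-scheme. In characteristic zero, it is an integral projective flat $\mathbb Z$-scheme, and line bundles on it carry hermitian metrics. A line bundle is *effective* if it has a nonzero section, of supremum norm at most $1$ in the hermitian case. We write line bundles additively and omit pullbacks.

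We use the following facts (see [La, §1.6], [Mo, §§1–2] and [I, Theorem 2.9(1)]).

* **(F1)** An intersection number of nef bundles is nonnegative. This remains true if one factor is only assumed effective.
* **(F2)** Let $\mathcal W\to S$ be a surjective morphism of models, with generic fibre $W$ of dimension $r$. If the $M_i$ come from $S$, then
$$(M_1\cdots M_{\dim S}N_1\cdots N_r)_{\mathcal W}=(M_1\cdots M_{\dim S})_S\,(N_1\cdots N_r)_W.$$
* **(F3)** If $A,A'$ are nef real classes and $\Theta$ is a product of nef classes of complementary degree, then $(AA'\Theta)^2\ge(A^2\Theta)(A'^2\Theta)$.

The next lemma is a known form of the reverse Khovanskii–Teissier inequality; compare [D] and [HS, §2]. It holds on models and on projective varieties over a field.

**Lemma 1.** *Let $A,L,N_1,\dots,N_r$ and all factors of $\Theta$ be nef. When the denominators are positive,*
$$\frac{A N_1\cdots N_r\Theta}{L N_1\cdots N_r\Theta}\le2^r\,\frac{A L^r\Theta}{L^{r+1}\Theta}.$$

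*Proof.* By continuity we may assume that all classes are ample. For $r=1$, put $a=LN_1\Theta$ and $a'=LA\Theta$. Applying (F3) to $L$ and $aA+a'N_1$ gives
$$(2aa')^2\ge(L^2\Theta)\cdot2aa'(AN_1\Theta),$$
which is the claim. In general, replace the $N_j$ by $L$ one at a time. ∎

**Lemma 2.** *Let $\pi:\mathcal Y\to S$ be a surjective morphism of models and $E$ a line bundle on $\mathcal Y$. Let $\sigma\neq0$ be a section of $E$ on the generic fibre $Y$. There is a line bundle $M$ on $S$ such that $E+M$ is effective on every model $\mathcal W\to\mathcal Y$ whose generic point maps into $Y\setminus\{\sigma=0\}$.*

*Proof.* The section $\sigma$ determines a rank one subsheaf of $\pi_*E$. Its twist by a sufficiently ample $M$ has a nonzero section. This is a section of $E+M$ with the same zeros on $Y$ as $\sigma$. In characteristic zero, scale the metric of $M$ so that this section has norm at most $1$. ∎

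### Heights

Fix a normal model $B$ with function field $K$, of dimension $b+1$, and an ample line bundle $H$ on $B$. Let $A$ be the nef bundle $\mathcal O(1)$ on $\mathbb P^N_B$, with the Fubini–Study metric in characteristic zero. Put $e=k+1$.

For any finite set of indices $n$, there is a model $\mathcal W\to B$ with function field $K(V)$ on which the maps $f^n|_V$ extend to morphisms to $\mathbb P^N_B$: take the closure of their joint graph. Let $W$ be its generic fibre and $A_n$ the pullback of $A$ by the $n$-th map. For a parameter $c\ge1$, set
$$L_n=A_n+cH,\qquad \langle N_1\cdots N_e\rangle=(N_1\cdots N_eH^b)_{\mathcal W},\qquad h_n=\langle L_n^e\rangle.$$
By (F2), these numbers are independent of $\mathcal W$, and
$$h_n=\langle A_n^e\rangle+ec\,(H^{b+1})\deg(f^n_*V).$$
So changing $c$ changes $h_n$ by a bounded factor and does not affect $\underline\alpha,\overline\alpha,\alpha^*$.

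Each $L_n$ is nef and big on $W$, so
$$\langle L_{n_0}\cdots L_{n_k}\rangle\ge\langle HL_{n_1}\cdots L_{n_k}\rangle\ge(H^{b+1})>0.$$
If $k=0$ and the orbit is infinite, then $h_n\to\infty$ by the Northcott property [Mo, Z].

Write $E\preceq E'$ if $\langle(E'-E)N_1\cdots N_k\rangle\ge0$ for all nef $N_i$, on every such $\mathcal W$. When $S=B$, Lemma 2 and (F2) give
$$0\preceq E+\kappa H \tag{1}$$
for a constant $\kappa\ge0$ depending only on $E$ and $\sigma$.

**Lemma 3.** *There are $C_0\ge1$ and a proper closed $Z_0\subset X$, independent of $V$ and $c$, such that $L_{n+1}\preceq C_0L_n$ for all $n$, and $L_n\preceq C_0L_{n+1}$ whenever $V_n\not\subset Z_0$.*

*Proof.* Let $A',A''$ be the pullbacks of $A$ by the two projections from the graph of $f$. Cover the domain of $f$ by finitely many open sets on which $f$ is given by forms of some degree $D\ge1$ without common zeros. Each such expression gives a section of $DA'-A''$ with no zeros over that open set. By (1), $A_{n+1}\preceq DA_n+\kappa H$ with uniform $D,\kappa$. Since $c\ge1$, we get $L_{n+1}\preceq(D+\kappa)L_n$.

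Since $A''$ is big on the graph, $DA''-A'$ has a nonzero section for large $D$. Let $Z_0$ be the first projection of its zero locus and argue in the same way. ∎

In particular,
$$h_{n+1}\le C_0^eh_n\ \text{ always},\qquad h_{n+1}\ge C_0^{-e}h_n\ \text{ if }V_n\not\subset Z_0. \tag{2}$$

### Slopes

For a fixed integer $m\ge1$, define
$$\rho_i(n)=\left(\frac{\langle L_{n+m}^{i}L_n^{e-i}\rangle}{\langle L_{n+m}^{i-1}L_n^{e-i+1}\rangle}\right)^{1/m},\qquad 1\le i\le e.$$
By (F3) and Lemma 3,
$$C_0\ge\rho_1(n)\ge\dots\ge\rho_e(n),\qquad \prod_{i=1}^e\rho_i(n)=\Big(\frac{h_{n+m}}{h_n}\Big)^{1/m}. \tag{3}$$
Moreover, $\rho_e(n)\ge C_0^{-1}$ if none of $V_n,\dots,V_{n+m-1}$ lies in $Z_0$.

### Return times

A set of integers has *Banach density zero* if it has $o(\ell)$ elements in intervals of length $\ell$, uniformly in the interval.

**Lemma 4.** *If the orbit of $V$ is dense and $Z\subsetneq X$ is closed, then $\{n:V_n\subset Z\}$ has Banach density zero.*

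*Proof.* For a continuous self-map of a Noetherian space, the return set of an orbit to a closed set is a finite union of arithmetic progressions and a set of Banach density zero [BGT, Theorem 1.4]. Apply this to the subspace $\{\omega_n:n\ge0\}$ of $X$.

Suppose an infinite progression of difference $r$ occurred. Then all but finitely many $V_n$ would lie in the union of the closures of $f^i(Z\cap U_i)$ for $0\le i<r$, where $U_i$ is the open set on which $f$ can be iterated $i$ times. These closures have dimension less than $d$, which contradicts density. ∎

## 3. A recursive inequality for each slope

Let $Y_m\subset X^3$ be the closure of the image of $(\mathrm{id},f^m,f^{2m})$. Let $A_-,A_\circ,A_+$ be the pullbacks of $A$ from the three factors. The mixed degree formula (4) below, and essentially the case $s=0$ of the next lemma, are due to Xie [X1].

**Lemma 5.** *Let $\tau>0$ occur exactly $s$ times among the $\mu_i$, where $0\le s<d$. Put $Q=\tau^{-m}A_++\tau^mA_-$. There is $\theta>1$ such that, for all large $m$,*
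$$(Q^{d-s}A_\circ^s)_{Y_m}>d\,\theta^m\,(Q^{d-s-1}A_\circ^{s+1})_{Y_m}.$$

*Proof.* Write $\approx$ for equality up to a factor $\exp(o(m))$, and put $T(i,j)=A_+^iA_\circ^{d-i-j}A_-^j$. By the projection formula and the definition of dynamical degrees,
$$T(i,0)\approx(\lambda_d\lambda_i)^m,\qquad T(0,j)\approx\lambda_{d-j}^m,\qquad T(d-j,j)\approx\lambda_{d-j}^{2m}.$$
For $1\le i\le d-j$, Lemma 1 gives
$$\frac{T(i,j)}{T(i-1,j)}\le2^j\frac{T(i,0)}{T(i-1,0)}\approx\mu_i^m.$$
The product over $i$ of either side is $\approx\lambda_{d-j}^m$. So each inequality is an equality up to $\exp(o(m))$, and
$$T(i,j)\approx(\lambda_i\lambda_{d-j})^m. \tag{4}$$

Put $u_i=\lambda_i\tau^{-i}$. Expanding and using (4) gives
$$Q^{d-r}A_\circ^r\approx\Big(\tau^d\max_{0\le i\le d-r}u_iu_{i+r}\Big)^m.$$
Since $u_i/u_{i-1}=\mu_i/\tau$, the sequence $(u_i)$ attains its maximum $u$ at exactly $s+1$ consecutive indices. Hence $\max_i u_iu_{i+s}=u^2>\max_i u_iu_{i+s+1}$, and the lemma follows. ∎

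**Proposition 6.** *Let $\tau>0$ have multiplicity $t\ge0$ in $\mathcal M_k$. There is $\eta_\tau>1$ such that, for every large $m$, there are a proper closed $Z\subset X$ and a constant $c_0$ with the following property.*

*Let $c\ge c_0$, and let $V$ be any $k$-dimensional subvariety with well-defined dense orbit. Then for all large $n$ with $V_n\not\subset Z$, and all $1\le i\le e-t$,*
$$\rho_{i+t}(n)>\tau/\eta_\tau\quad\Longrightarrow\quad\rho_i(n+m)>\tau\eta_\tau.$$

*Proof.* We may assume $t\le k$, since otherwise the statement is empty. Let $s$ be the multiplicity of $\tau$ among the $\mu_i$. Then $t=s+1$ if $\tau=1$ and $k\ge1$, and $t=s$ otherwise. In particular $s\le k<d$.

Take $\theta$ from Lemma 5. If $\tau\ne1$, decrease it so that $1<\theta<\max(\tau,\tau^{-1})$. Fix $1<\eta_\tau<\theta$ and a large $m$.

*Step 1: a section on a generic linear section.* Let $\mathcal Y$ be the closure of $Y_m$ in the triple product of $\mathbb P^N_B$ over $B$. Let $S=B\times(\check{\mathbb P}^N)^s$ parametrize $s$-tuples of hyperplanes. Let $\xi_1,\dots,\xi_s$ be the nef bundles $\mathcal O(1)$ of its dual projective spaces.

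Let $\mathcal Y'\subset\mathcal Y\times_BS$ be the locus where the middle coordinate lies on all $s$ hyperplanes. It is a Zariski locally trivial $(\mathbb P^{N-1})^s$-bundle over $\mathcal Y$, so it is integral. Its generic fibre $Y'$ over $S$ is the intersection of $s$ generic members of a base point free system in $|A_\circ|$. Thus $Y'$ has dimension $d-s$, and its intersection numbers are computed on $Y_m$ by multiplying by $A_\circ^s$.

Siu's criterion says that, on an integral projective variety of dimension $r$, a difference $P-P'$ of nef classes is big if $P^r>rP^{r-1}P'$. See [La, Theorem 2.2.15], whose proof works over any infinite field. By Lemma 5, we can therefore choose positive rationals $a_+\le\tau^{-m}$, $a_-\le\tau^m$ and $a\ge\theta^m$ such that
$$E=a_+A_++a_-A_--aA_\circ$$
is big on $Y'$. Choose a nonzero section $\sigma$ of a positive multiple of $E|_{Y'}$. Lemma 2 provides a corresponding $\mathbb Q$-line bundle $M$ on $S$.

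Let $\mathcal D\subsetneq\mathcal Y'$ be the closure of the zero locus of $\sigma$. The map $\mathcal Y'\to\mathcal Y$ is open. So the points of $Y_m$ whose entire fibre lies in $\mathcal D$ form a proper closed subset. Let $Z\subsetneq X$ be its first projection.

*Step 2: restriction to $V$.* Suppose $V_n\not\subset Z$. Map $\mathcal W$ to $\mathcal Y$ by $(f^n,f^{n+m},f^{n+2m})$, and let $\mathcal W'=\mathcal W\times_{\mathcal Y}\mathcal Y'$. This is a model. Since $\dim V_{n+m}=k\ge s$, it surjects onto $S$, with generic fibre of dimension $k-s$. By the choice of $Z$, its generic point maps into $Y'\setminus\{\sigma=0\}$. So a positive multiple of $E+M$ is effective on $\mathcal W'$.

Write $L_-=L_n$, $L_\circ=L_{n+m}$ and $L_+=L_{n+2m}$. On $\mathcal W'$, consider the products of nef classes
$$\Omega=H^b\xi_1^N\cdots\xi_s^N,\qquad \Theta=L_+^{i-1}L_-^{e-i-t}H^{t-s}\,\Omega.$$
Here $\Omega$ has $\dim S-1$ factors and $\Theta$ has $\dim\mathcal W'-1$ factors.

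By (F2), $(H\Omega)_S=(H^{b+1})>0$. Also $M\Theta=\kappa H\Theta$, where $\kappa=(M\Omega)_S/(H\Omega)_S$ is independent of $V,n,c$. By (F1), $(E+\kappa H)\Theta\ge0$. Since the three bundles $A_-,A_\circ,A_+$ are nef, this gives
$$(\tau^{-m}L_++\tau^mL_--\theta^mL_\circ)\Theta\ \ge\ \big(c(\tau^m+\tau^{-m}-\theta^m)-\kappa\big)H\Theta. \tag{5}$$

We claim that $L_\circ\Theta>0$. For $N_j\in\{L_-,L_\circ,L_+\}$, (F2) gives
$$H\Omega N_1\cdots N_{k-s}=(H^{b+1})(N_1\cdots N_{k-s}L_\circ^s)_W>0.$$
If $t=s+1$, then $L_\circ\Theta$ is such a number. If $t=s$, then $H\Theta$ is such a number and $L_\circ\Theta\ge H\Theta$. This proves the claim.

Next, the right side of (5) is at least $-\frac12\theta^mL_\circ\Theta$. There are three cases.

* If $\tau\ne1$, it is nonnegative once $c\ge c_0$, because $\tau^m+\tau^{-m}>\theta^m$.
* If $\tau=1$ and $k\ge1$, it is zero. Indeed, $H\Theta$ has $\dim S+1$ factors coming from $S$.
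* If $\tau=1$ and $k=0$, it is independent of $n$, whereas $L_\circ\Theta=h_{n+m}\to\infty$. So the bound holds for large $n$.

Hence
$$\tau^{-m}\frac{L_+\Theta}{L_\circ\Theta}+\tau^m\frac{L_-\Theta}{L_\circ\Theta}\ge\frac{\theta^m}2. \tag{6}$$

*Step 3: comparison with the slopes.* By (F2) for $\mathcal W'\to\mathcal W$, any bundles $N_1,\dots,N_e$ on $\mathcal W$ satisfy
$$\big(N_1\cdots N_eH^b\xi_1^{N-1}\cdots\xi_s^{N-1}\big)_{\mathcal W'}=\langle N_1\cdots N_e\rangle.$$
In the first ratio of (6), use Lemma 1 to replace the $e-i$ factors $L_-^{e-i-t}H^{t-s}\xi_1\cdots\xi_s$ by $L_\circ$. In the second, replace the $i+t-1$ factors $L_+^{i-1}H^{t-s}\xi_1\cdots\xi_s$. We obtain
$$\frac{L_+\Theta}{L_\circ\Theta}\le2^k\frac{\langle L_+^iL_\circ^{e-i}\rangle}{\langle L_+^{i-1}L_\circ^{e-i+1}\rangle}=2^k\rho_i(n+m)^m,$$
$$\frac{L_-\Theta}{L_\circ\Theta}\le2^k\frac{\langle L_\circ^{i+t-1}L_-^{e-i-t+1}\rangle}{\langle L_\circ^{i+t}L_-^{e-i-t}\rangle}=2^k\rho_{i+t}(n)^{-m}.$$
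Since $m$ is large, (6) gives
$$\Big(\frac{\rho_i(n+m)}\tau\Big)^m+\Big(\frac\tau{\rho_{i+t}(n)}\Big)^m\ge2^{-k-1}\theta^m\ge2\eta_\tau^m.$$
If the second summand is less than $\eta_\tau^m$, the first exceeds $\eta_\tau^m$. ∎

## 4. Proof of Theorem A

### 4.1. Cutting the orbit into pieces

Fix $\varepsilon>0$. For each value $\mu\in\mathcal M_k$, choose an open interval $U_\mu$ with
$$\mu\in U_\mu\subset(\mu/\eta_\mu,\mu\eta_\mu),\qquad |\log(\rho/\mu)|<\varepsilon/e\ \text{ for }\rho\in U_\mu.$$
Choose these intervals with disjoint closures.

By compactness, there is a finite set $T\subset(0,\infty)\setminus\mathcal M_k$ such that the intervals $(\tau/\eta_\tau,\tau\eta_\tau)$, for $\tau\in T$, cover $[C_0^{-1},C_0]\setminus\bigcup U_\mu$. Enlarge $T$ so that it has a point between any two of the $U_\mu$.

Choose $m$, $c$ and a proper closed $Z_\varepsilon\supset Z_0$ for which Proposition 6 holds for all $\tau\in T\cup\mathcal M_k$. These choices depend on $V$ only through $k$. Call $j\ge0$ *good* if $jm$ is large enough for Proposition 6 and $V_n\not\subset Z_\varepsilon$ for $jm\le n<(j+1)m$. By Lemma 4, the other indices, called *bad*, have Banach density zero.

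Let $J$ be a maximal interval of good indices, and let $\tau\in T$. Proposition 6 with $t=0$ shows that once $\rho_i(jm)>\tau/\eta_\tau$, we have $\rho_i(j'm)>\tau\eta_\tau$ for all later $j'\in J$. This has two consequences.

* Apart from at most $e|T|$ exceptions, each $j\in J$ has a *type* $\nu_1\ge\dots\ge\nu_e$, defined by $\rho_i(jm)\in U_{\nu_i}$.
* Each $\nu_i$ is nondecreasing in $j\in J$.

So $J$ splits into a bounded number of intervals, with bound independent of $J$, each of which is a singleton or has constant type.

Suppose $j,j+1\in J$ have the same type. If some value $\mu$ occurred in this type more often than its multiplicity $t$ in $\mathcal M_k$, then $\nu_i=\nu_{i+t}=\mu$ for some $i$. Proposition 6 with $\tau=\mu$ would give $\rho_i((j+1)m)>\mu\eta_\mu$, which is outside $U_\mu$. This is a contradiction, so $\nu_1\cdots\nu_e\in\mathcal P_k$.

Treat the bad indices as singletons. Using (3), we have partitioned the nonnegative integers into intervals, called *pieces*, with the following properties.

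**(a)** An interval of length $\ell$ meets $o(\ell)$ pieces, uniformly in the interval.

**(b)** Each piece that is not a singleton has a *label* $P\in\mathcal P_k$ such that, for every $j$ in the piece,
$$\Big|\frac1m\log\frac{h_{(j+1)m}}{h_{jm}}-\log P\Big|\le\varepsilon.$$

Call a label *persistent* if it labels an infinite piece or arbitrarily long pieces. Pieces without a persistent label have bounded length. Hence (a) gives:

**(c)** Outside a set of Banach density zero, every index lies in a piece with a persistent label.

### 4.2. Proof of (1)

Let $P$ be the largest persistent label. Applying (b) on long pieces gives $\log\alpha_f^*(V)\ge\log P-\varepsilon$.

Conversely, cut $[n,n+\ell]$ into blocks $[jm,(j+1)m]$ and at most $2m$ remaining steps. Use (b) on blocks with a persistent label, and the upper bound in (2) elsewhere. By (c),
$$\log(h_{n+\ell}/h_n)\le\ell(\log P+\varepsilon)+o(\ell),$$
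uniformly in $n$. Thus $|\log\alpha_f^*(V)-\log P|\le\varepsilon$. Since $\mathcal P_k$ is finite and $\varepsilon$ is arbitrary, $\alpha_f^*(V)\in\mathcal P_k$. ∎

### 4.3. Proof of (3)

Choose $\varepsilon_0>0$ so that the logarithms of distinct elements of $\mathcal P_k$ differ by more than $2\varepsilon_0$. Let $Z_f$ be the union over $k<d$ of the sets $Z_{\varepsilon_0}$.

Suppose only finitely many $V_n$ lie in $Z_f$. Then $|\log(h_{n+1}/h_n)|$ is bounded, by (2). The partition for $\varepsilon_0$ has an infinite piece, with label $P_0$, say. Therefore
$$|\log(h_{n+\ell}/h_n)-\ell\log P_0|\le\varepsilon_0\ell+O(1),$$
uniformly in $n$.

For $\varepsilon\le\varepsilon_0$, every persistent label $P$ then satisfies $|\log(P/P_0)|\le2\varepsilon_0$, so $P=P_0$. By (b), (c) and the boundedness just noted,
$$|\log(h_{n+\ell}/h_n)-\ell\log P_0|\le\varepsilon\ell+o(\ell),$$
uniformly in $n$. Letting $\varepsilon\to0$ gives $\alpha_f(V)=\alpha_f^*(V)=P_0$. ∎

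### 4.4. Proof of (2)

We adapt the linear algebra of [KS2]. Since $X$ is normal and $K$ is finitely generated, $\operatorname{Pic}(X)$ is finitely generated (see [Ka]). Choose a basis $D_1,\dots,D_r$ of $\operatorname{Pic}(X)_{\mathbb Q}$ consisting of very ample bundles. Give each a model of the form $\mathcal O(1)+H$, as in §2.

Let $g_n$ be the vector of all mixed degrees $D_{a_1}\cdots D_{a_k}$ of $f^n_*V$. Let $v_n$ be the vector of all its mixed heights $\langle D_{a_0}\cdots D_{a_k}\rangle$. All implied constants below are independent of $n$, $j$ and $\ell$.

For ample $D,D'$, the bundle $qD-D'$ is globally generated for large $q$. Applying (1) to generating sections gives
$$\|v_n\|\asymp h_n,\qquad \|g_n\|\ll h_n.$$
Each $f^*D_a$ is a rational combination of $D_1,\dots,D_r$ on $X$. On a common model, the two sides differ by a class $E$ that is trivial on the generic fibre. By (1), $-\kappa H\preceq E\preceq\kappa H$. Multilinearity and the projection formula therefore give fixed matrices $G,F$ with
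$$g_{n+1}=Gg_n,\qquad v_{n+1}=Fv_n+O(\|g_n\|).$$

Put $\beta=\underline\alpha_f(V)$. Choose $\gamma'>\gamma>\beta$ so that $F$ has no eigenvalue with modulus in $(\beta,\gamma']$. The spectral radius of $G$ on the span of the $g_n$ is $\lim\|g_n\|^{1/n}\le\beta$. Hence $\|g_{n+j}\|\ll\gamma^j\|g_n\|$.

Write $v_n=v_n^++v_n^-$ according to the generalized eigenspaces of $F$ with modulus $>\beta$ and $\le\beta$. Solving the recurrence backwards on the first summand gives
$$\|v_n^+\|\ll\gamma'^{-j}\|v_{n+j}\|+\sum_{i<j}(\gamma/\gamma')^i\|g_n\|.$$
By the definition of $\beta$, the first term tends to zero along a subsequence of $j$. So $\|v_n^+\|\ll\|g_n\|$, and thus $\|v_{n+\ell}^+\|\ll\gamma^\ell\|g_n\|$.

Solving forwards on the second summand gives
$$\|v_{n+\ell}^-\|\ll\gamma^\ell\|v_n\|+\ell\gamma^\ell\|g_n\|.$$
Therefore $h_{n+\ell}\ll(\ell+1)\gamma^\ell h_n$, and $\alpha_f^*(V)\le\gamma$. Letting $\gamma\to\beta$ gives $\underline\alpha=\overline\alpha=\alpha^*$. ∎

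## 5. Proof of Theorem B

The map is polynomial, so the orbit is well defined. It has degree $2$ on the generic fibre over a linear automorphism of $\mathbb P^2$. The product formula for dynamical degrees [D, T] gives $\lambda_1=\lambda_2=\lambda_3=2$. So the multipliers are $2,1,1$.

Write $f^n(x)=(t^n,(1-t)^n,w_n)$. Then
$$w_{n+1}=\phi_nw_n^2+t,\qquad \phi_n=t^n+(1-t)^n-1.$$
The sequence $\phi_n$ is essentially Lech's classical counterexample to the Skolem–Mahler–Lech theorem in characteristic $p$. It vanishes exactly at $n=1,p,p^2,\dots$. Indeed, $\phi_0=1$, $\phi_1=0$ and $\phi_{pn}=\phi_n^p$. If $n>1$ is prime to $p$, the coefficient of $t$ in $\phi_n$ is $-n\ne0$.

Put $d_n=\deg w_n\ge1$. If $n$ is a power of $p$, then $d_{n+1}=1$. Otherwise $d_{n+1}=2d_n+\deg\phi_n$, with $0\le\deg\phi_n\le n$. Hence
$$2^{n-p^j-1}\le d_n\le(n+1)2^{n-p^j-1}\qquad(p^j<n\le p^{j+1}).$$
The Weil height of $f^n(x)$ is $\max(n,d_n)$. So $\underline\alpha=1$, attained along $n=p^j+1$, and $\overline\alpha=2^{1-1/p}$, attained along $n=p^{j+1}$.

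To prove density, suppose that $\sum_{i=0}^r a_i(u,v)w^i$ vanishes on the orbit, with $a_i\in\mathbb F_p[t][u,v]$ and $a_r\ne0$. If $a_r$ has $q$ monomials in $u,v$, then $a_r(t^n,(1-t)^n)$ is a nontrivial combination of $q$ geometric progressions with distinct nonzero ratios. By the Vandermonde determinant, it cannot vanish at $q$ consecutive integers.

For large $j$, choose $n\in(p^{j+1}-q,p^{j+1}]$ at which it is nonzero. The evaluated coefficients have degree $O(n)$ in $t$, while $d_n/n\to\infty$. So the term with $i=r$ has strictly larger degree than all the others, a contradiction.

Finally, Theorem A shows that $\alpha^*$ is a multiplier. Since $\alpha^*\ge\overline\alpha>1$, it equals $2$. ∎

## 6. Proof of Theorem C

Let $h\ge0$ be the naive Weil or Moriwaki height on $\overline K$. It is Galois invariant, has the Northcott property, and satisfies
$$h(ab)\le h(a)+h(b),\qquad h(a+b)\le h(a)+h(b)+O(1),\qquad h(a^r)=|r|h(a).$$

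*Two auxiliary functions.* Enlarge $K$ so that $Z$ and the orbit $(y_n)$ are defined over it. A linear form whose coefficients are linearly independent over $K$ vanishes at no $K$-point of projective space. So after another finite extension, the whole orbit lies in an affine chart $U\subset Y$. Let $z_1,\dots,z_N$ be its coordinates, and let $\phi_1,\dots,\phi_r$ generate the ideal of $Z\cap U$.

Take a Galois extension $K'/K$ of degree at least $\max(r,N)$, with basis $(\vartheta_i)$. Put
$$\phi=\sum_i\vartheta_i\phi_i,\qquad \psi=\sum_i\vartheta_iz_i,\qquad a_n=1+\sum_ih(z_i(y_n)).$$
Then $\phi(y_n)=0$ if and only if $y_n\in Z$. Also, each $z_i(y_n)$ is a fixed linear combination of the Galois conjugates of $\psi(y_n)$. Hence $1+h(\psi(y_n))\asymp a_n$.

By Northcott, $a_n\to\infty$. Discard an initial segment of the orbit, which does not change $\liminf n_j/n_{j+1}$. We may then assume that $y_0\in Z$ and that
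$$h(\psi(y_n))\ge\delta a_n,\qquad a_{n+1}\le Ca_n$$
for all $n$, with constants $\delta>0$ and $C\ge1$. The second inequality comes from (2).

*The map.* Define
$$f(y,w)=\big(g(y),\ \phi(y)w^D+\psi(y)\big),\qquad x=(y_0,0).$$
This map is dominant and is regular at every point $f^n(x)=(y_n,w_n)$. The product formula for dynamical degrees gives $\lambda_1(f)\ge D$.

If $y_n\in Z$, then $w_{n+1}=\psi(y_n)$. So $f^{n+1}(x)$ has height $O(a_n)=O(C^n)$. This happens infinitely often, so $\underline\alpha_f(x)\le C$.

If $y_n\notin Z$, then $h(w_{n+1})\ge Dh(w_n)-C_1a_n$, with $C_1$ independent of $D$. Take $D\ge\max(4C,\,2CC_1/\delta)$. We claim that, for $n\ge1$,
$$h(w_n)\ge\frac\delta C\,a_n,\qquad\text{and}\qquad h(w_{n+1})\ge\frac D2h(w_n)\ \text{ if }y_n\notin Z. \tag{7}$$
For each $n$, the first inequality implies the second by the choice of $D$. If $y_{n-1}\in Z$, the first holds because $h(w_n)\ge\delta a_{n-1}$. Otherwise it follows from both inequalities at $n-1$, since $D/2\ge C$. This proves (7) by induction.

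By (7), $h(w_{n_{j+1}})\gg(D/2)^{n_{j+1}-n_j-1}$. This gives the stated lower bound for $\overline\alpha_f(x)$.

*Density.* Suppose a nonzero polynomial in $w$, with coefficients regular on $U$, vanishes on the orbit. Whenever its leading coefficient is nonzero at $y_n$, the usual height bound for roots gives $h(w_n)\ll a_n$.

By Lemma 4, there are arbitrarily long runs of indices on which both $\phi$ and that leading coefficient are nonzero. Along such a run, (7) shows that $h(w_n)/a_n$ starts at $\delta/C$ or more and at least doubles at each step. This is a contradiction.

*The implication.* The pair $(f,x)$ violates KSC. So KSC implies that every well-defined dense orbit on a normal projective variety is generic. The same then holds without normality, because such orbits lift to the normalization.

Now take any infinite well-defined orbit. After discarding finitely many terms and splitting the indices into arithmetic progressions, each suborbit is dense in an irreducible variety on which an iterate acts dominantly. By genericity, a closed set either contains that suborbit or meets it finitely often. So every return set is a finite union of arithmetic progressions and a finite set. This is also clear for finite orbits, and it is the dynamical Mordell–Lang conjecture. ∎
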